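\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\LIS}{\operatorname{LIS}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\numberwithin{equation}{section}

\title{The order of the longest increasing subsequence\\ of a random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

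\begin{document}
\maketitle

\begin{abstract}
Let $L_n$ be the length of the longest weakly increasing subsequence of an $n$-step random walk on $\R$ whose steps have mean zero and finite positive variance. Angel, Balka and Peres proved that $\E L_n\le n^{1/2+o(1)}$ and asked for a bound of the form $\sqrt n\log^a n$.

We prove that $\E L_n\le C\sqrt n\log^{3/2}n$ for every such walk. This order is attained if and only if the steps lie in $d\Z$ for some $d>0$. In particular, it is the true order for the simple random walk.

If the step distribution has an absolutely continuous component, we show that the order is $\sqrt n\log^{3/4}n$. The growth rate $\sqrt n\log n$ conjectured from simulations is therefore incorrect in both cases.
\end{abstract}

\section{Introduction}

Given $S\colon\N\to\R$, call a set $A\subset\N$ {\bf increasing} if $S(i)\le S(j)$ whenever $i<j$ belong to $A$. Write $\LIS(S|_{[0,n)})$ for the largest size of an increasing subset of $[0,n)$. Throughout, $S(n)=X_1+\dots+X_n$ is a random walk with i.i.d.\ steps of mean zero and variance $\sigma^2\in(0,\infty)$, and
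\[
L_n=\LIS(S|_{[0,n)}).
\]
The walk is {\bf arithmetic} if $X_1\in d\Z$ almost surely for some $d>0$.

For $n$ independent uniform variables, the longest increasing subsequence has length $(2+o(1))\sqrt n$ in probability \cite{LS,VK}. The problem for random walks was first studied by Angel, Balka and Peres \cite{ABP}. They showed that with high probability
\[
L_n\le\sqrt n\,\exp\big(C\sqrt{\log n\log\log n}\big).
\]
They also proved $\E L_n\ge c\sqrt n\log n$ for the simple random walk, while for general steps the known lower bound was $c\sqrt n$. They asked whether $L_n\le\sqrt n\log^an$ with high probability for some $a$, at least for the simple random walk \cite[Question~5.1]{ABP}. Pemantle and Peres \cite{PP} showed that the exponent $1/2$ can fail when the variance is infinite. Later work on the finite variance case has been numerical. It led to the conjecture that $\E L_n$ has order $\sqrt n\log n$, both for continuous steps \cite{M,MSH} and for integer steps \cite{MF}.

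Our first theorem answers the question of \cite{ABP}, with no further assumption on the steps.

\begin{mainthm}\label{T:UB}
There is a constant $C$ such that for all $n\ge2$ and $\ell\in\N^+$,
\[
\P\big(L_n\ge\ell\,C\sqrt n\log^{3/2}n\big)\le e^{-\ell}.
\]
\end{mainthm}

This bound is optimal, and we can say exactly which walks attain it.

\begin{mainthm}\label{T:LB}
If $S$ is arithmetic, there is a constant $C$ such that for every $\eps>0$ and all large $n$,
\[
\P\big(L_n<\eps\sqrt n\log^{3/2}n\big)\le C\eps .
\]
If $S$ is not arithmetic, then $\E L_n=o(\sqrt n\log^{3/2}n)$.
\end{mainthm}

For steps with a density, the power of the logarithm is halved.

\begin{mainthm}\label{T:AC}
Suppose that the law of $X_1$ has a nonzero absolutely continuous component. There is a constant $C$ such that for every $\eps>0$, all large $n$ and all $\ell\in\N^+$,
\[
\P\big(L_n\ge\ell\,C\sqrt n\log^{3/4}n\big)\le e^{-\ell}
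\quad\text{and}\quad
\P\big(L_n<\eps\sqrt n\log^{3/4}n\big)\le C\eps .
\]
\end{mainthm}

\begin{corollary}
Up to constant factors, $\E L_n$ equals $\sqrt n\log^{3/2}n$ for the simple random walk and $\sqrt n\log^{3/4}n$ for the Gaussian random walk.
\end{corollary}

The following heuristic, which is not used in the proofs, explains the exponents. Suppose that an increasing set takes about $m$ visits from each level. In a block of levels, we may try to take $\beta$ fewer visits per level in the lower half and $\beta$ more in the upper half. This changes the number of visits available by a random amount of order $\sqrt\beta$ per level, and we make the change only when it is favourable. Over $K\asymp\log n$ scales the gains add up to $K\sqrt\beta$. The shifts come with both signs and add up to $\beta\sqrt K$. Setting both equal to $m$ gives $m\asymp K^{3/2}$. If the steps have a density, then $m$ visits to a unit interval contain only about $\sqrt m$ increasing ones, which gives $K^{3/4}$.

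This balance between gain and roughness comes from the work of Leighton and Shor \cite{LSh} on minimax matching, where it produces a factor $\log^{3/4}n$; see also \cite{T}. It appears in the random field Ising model \cite{DW}, in hierarchical last passage percolation \cite{GGN}, and in variational problems with white noise \cite{COP,OPW}. We borrow from this literature the use of triangular perturbations for the lower bound and of a quadratic energy for the upper bound. In those models the environment is a given field of weights. Here it is the local time of the walk, and the results of those papers are not used.

Theorem~\ref{T:UB} is proved in Section~\ref{s:upper} and the arithmetic lower bound in Section~\ref{s:lower}. Section~\ref{s:non} treats non-arithmetic walks, and Section~\ref{s:open} lists what remains open. Positive constants $c,C$ may depend on the law of $X_1$ and may change from line to line. By Chernoff's bound we mean that a sum of independent $[0,1]$-valued variables with total mean at least $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/8}$.

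\section{Upper bound}\label{s:upper}

We first prove the bound in a branching model, which is the classical description of the upcrossings of a simple random walk \cite{K}. We then pass to general walks by Skorokhod embedding.

Let $H=2^K$ with $K$ large. Let $\xi_{x,i}$, for $x,i\ge1$, be independent with $\P(\xi_{x,i}=j)=2^{-j-1}$ for $j\in\N$, and put $\Psi_x(q)=\sum_{i=1}^q\xi_{x,i}$.

\begin{defn}
A {\bf trajectory} is a sequence of integers $q_0,\dots,q_H\in[0,2KH]$ whose {\bf masses} $m_x=q_x-\Psi_x(q_{x-1})$, $1\le x\le H$, are all nonnegative.
\end{defn}

\begin{prop}\label{P:traj}
With probability tending to $1$ as $K\to\infty$, every trajectory satisfies $\sum_xm_x\le CHK^{3/2}$.
\end{prop}

\subsection{Estimates for constant masses}

A {\bf block} is a set of integers $J=(y,y+k]\subset(0,H]$, where $k=|J|$ is a power of $2$ that divides $y$. For $P=(a,s)\in\N^2$, start from $q_y=a$, put $q_x=\Psi_x(q_{x-1})+s$ for $x\in J$, and let $\Phi_J(P)=q_{y+k}$. The function $\Phi_J$ is nondecreasing in both arguments, satisfies $\Phi_J(a,s)\ge s$, and depends only on the $\xi_{x,i}$ with $x\in J$. Define
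\[
Y_J(a,s)=\frac{\Phi_J(a,s)-a}{|J|}-s,\qquad
\rho_J\big((a,s),(a',s')\big)=\frac{|a-a'|}{|J|}+|s-s'|.
\]
We drop the index $J$ when the block is fixed.

\begin{lemma}\label{L:inc}
For all $P,P'\in\N^2$ and $t>0$,
\[
\P\Big(|Y(P)-Y(P')|\ge C\big(\sqrt{t\rho(P,P')}+t\big)\Big)\le2e^{-t}.
\]
\end{lemma}

\begin{proof}
Suppose first that $P-P'=(\alpha,\gamma)$ with $\alpha,\gamma\ge0$. The difference of the two sequences is a Galton--Watson process $D_0,\dots,D_k$ with $D_0=\alpha$ and $\gamma$ immigrants per generation. The function $\psi(\theta)=\log\E e^{\theta\xi_{1,1}}=-\log(2-e^\theta)$ satisfies $\theta\le\psi(\theta)\le\theta+2\theta^2$ for $|\theta|\le1/4$. Let $|u|\le1/8$, $\theta_0=u/k$ and $\theta_{j+1}=\psi(\theta_j)$. By induction on $j\le k$ we have $|\theta_j|\le2|\theta_0|$ and $\theta_0\le\theta_j\le\theta_0+8j\theta_0^2$. Hence
\[
\log\E e^{\theta_0D_k}=\alpha\theta_k+\gamma\sum_{j<k}\theta_j\le(\theta_0+8k\theta_0^2)(\alpha+k\gamma).
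\]
Equivalently, $\E e^{u(Y(P)-Y(P'))}\le e^{8u^2\rho(P,P')}$. Markov's inequality, optimized over $|u|\le1/8$, gives the claim in this case. In general, compare $P$ and $P'$ with their coordinatewise minimum.
\end{proof}

For $0<\lambda\le1$ and $P_0\in\N^2$ define the nonnegative variable
\begin{equation}\label{eq:Z}
Z_J(P_0)=\lambda\sup_{P\in\N^2}\big(|Y_J(P)-Y_J(P_0)|-\lambda\rho_J(P,P_0)\big).
\end{equation}

\begin{lemma}\label{L:mod}
We have $\E e^{cZ_J(P_0)}\le C$, uniformly in $J$, $P_0$ and $\lambda$.
\end{lemma}

\begin{proof}
Let $\Omega(R)$ be the maximum of $|Y(P)-Y(P_0)|$ over the ball $\rho(P,P_0)\le R$. We first show by chaining that
\begin{equation}\label{eq:osc}
\P\big(\Omega(R)>C\sqrt{Rt}\big)\le e^{-t}\qquad\text{for }R\ge t\ge1.
\end{equation}
Let $i_0=\lceil\log_2t\rceil$ and $i_1=\lceil\log_2R\rceil$. Obtain $\pi_iP$ from $P=(a,s)$ by rounding $a$ down to a multiple of $2^i|J|$ and $s$ down to a multiple of $2^i$. Put $\pi^+P=\pi_{i_0}P+(2^{i_0}|J|,2^{i_0})$. Since $\Phi$ is monotone,
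\[
Y(\pi_{i_0}P)-4t\le Y(P)\le Y(\pi^+P)+4t.
\]
So it suffices to bound the increments of $Y$ along the chains
\[
P_0,\ \pi_{i_1}P,\ \pi_{i_1-1}P,\ \dots,\ \pi_{i_0}P,\ \pi^+P.
\]
Assign level $i$ to the link ending at $\pi_iP$, and level $i_0$ to the last link. As $P$ ranges over the ball there are at most $C4^{i_1-i}$ links of level $i$, each of length at most $C2^i$. Apply Lemma~\ref{L:inc} to these with $t_i=t+2(i_1-i)+C$ in place of $t$. The failure probabilities sum to at most $e^{-t}$. Moreover $\sum_{i=i_0}^{i_1}(\sqrt{2^it_i}+t_i)\le C\sqrt{Rt}$, which proves \eqref{eq:osc}.

Now let $z\ge1$, and use \eqref{eq:osc} with $R_j=2^jz/\lambda^2$ and $t=z+j$ for all $j\ge0$. With probability at least $1-2e^{-z}$, for all $j$,
\[
\lambda\Omega(R_j)\le Cz\sqrt{2^j(1+j)}\le C'z+2^{j-1}z .
\]
If $R_{j-1}<\rho(P,P_0)\le R_j$ then $\lambda^2\rho(P,P_0)>2^{j-1}z$. Hence $Z_J(P_0)\le(C'+1)z$ on this event.
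\end{proof}

\subsection{Slopes of a trajectory}

\begin{defn}
Given a trajectory and a block $J=(y,y+k]$, put $a_J=q_y$ and $b_J=q_{y+k}$. The {\bf slope} on $J$ is
\[
s_J=\max\{s\in\N:\Phi_J(a_J,s)\le b_J\}.
\]
We write $P_J=(a_J,s_J)$ and $\bar m_J=|J|^{-1}\sum_{x\in J}m_x$.
\end{defn}

The slope is well defined because the masses are nonnegative. Note that $s_{\{x\}}=m_x$ and $a_J,s_J\le H^2$.

Take $\beta\in\N^+$ and set $\lambda=\beta^{-1/2}$ in \eqref{eq:Z}. Partition $\N^2$ into the {\bf cells}
\[
\big[i\beta|J|,(i+1)\beta|J|\big)\times\big[j\beta,(j+1)\beta\big),
\]
where $i$ is the column and $j$ the row. Let $\hat P_J$ be the lower left corner of the cell containing $P_J$, and abbreviate $Z_J=Z_J(\hat P_J)$. A {\bf run} is a sequence of consecutive blocks of equal length. The next lemma shows that a trajectory can make the variables $Z_J$ large only by changing its slope.

\begin{lemma}\label{L:run}
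With probability $1-o(1)$, for every $\beta\le H^2$, every trajectory and every run $J_1,\dots,J_r$,
\[
\sum_{i=1}^rZ_{J_i}\le C\Big(K+r+\lambda^2\sum_{i=1}^{r-1}|s_{J_{i+1}}-s_{J_i}|\Big).
\]
\end{lemma}

\begin{proof}
Fix $\beta$, the run and a first cell, and let $k=|J_1|$. Consider sequences of cells with lower left corners $Q_1,\dots,Q_r$ and rows $j_1,\dots,j_r$. Call such a sequence admissible if, for each $i<r$, the column of the $(i+1)$st cell meets the interval
\[
\big[\Phi_{J_i}(Q_i),\ \Phi_{J_i}\big(Q_i+(\beta k,\beta)\big)\big].
\]
The cells of a trajectory are admissible, because $a_{J_{i+1}}=b_{J_i}$ and
\begin{equation}\label{eq:bracket}
\Phi_J(a_J,s_J)\le b_J<\Phi_J(a_J,s_J+1).
\end{equation}
By \eqref{eq:Z} the interval above has length at most
\[
k\big(2\beta+2\lambda\beta+Z_{J_i}(Q_i)/\lambda\big)\le\beta k\big(4+Z_{J_i}(Q_i)\big),
\]
so it meets at most $6+Z_{J_i}(Q_i)$ columns. Let
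\[
\Sigma=\sum_{\text{admissible}}\exp\Big(c\sum_{i\le r}Z_{J_i}(Q_i)-\sum_{i<r}|j_{i+1}-j_i|\Big),
\]
with $c$ so small that $\E(6+Z)e^{cZ}\le C$ for each variable $Z$ of Lemma~\ref{L:mod}. Different blocks of the run are independent. Summing out the cells from last to first therefore gives $\E\Sigma\le C^r$, and so $\P(\Sigma>C^rH^{10})\le H^{-10}$.

There are at most $CH^8$ choices of $\beta$, the run and the first cell. Hence with probability $1-o(1)$ every term of every such sum is at most $C^rH^{10}$. Take logarithms and use $|j_{i+1}-j_i|\le1+|s_{J_{i+1}}-s_{J_i}|/\beta$.
\end{proof}

For a block $J$ with lower half $J_0$ and upper half $J_1$, put
\[
\Delta_J=s_{J_0}+s_{J_1}-2s_J,\qquad d_J=|s_{J_0}-s_{J_1}|,\qquad e_J=|s_{J_0}-s_J|+|s_{J_1}-s_J|.
\]
Note that $e_J=\max(d_J,|\Delta_J|)$.

\begin{lemma}\label{L:split}
For every trajectory and every $\beta$,
\[
|\Delta_J|\le3\lambda e_J+C\lambda^{-1}(1+Z_{J_0}+Z_{J_1}).
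\]
\end{lemma}

\begin{proof}
For a block $I$ let $\zeta_I=(4+2Z_I)/\lambda$. Since $\rho_I(P_I,\hat P_I)\le2\beta$, two applications of \eqref{eq:Z} give
\[
|Y_I(P)-Y_I(P_I)|\le\lambda\rho_I(P,P_I)+\zeta_I\qquad\text{for all }P.
\]
Together with \eqref{eq:bracket} this gives $0\le b_I-\Phi_I(P_I)\le(1+\lambda+\zeta_I)|I|\le2\zeta_I|I|$. Thus for all $P=(a,s)$,
\begin{equation}\label{eq:lin}
\left|\frac{\Phi_I(a,s)-b_I}{|I|}-\frac{a-a_I}{|I|}-(s-s_I)\right|\le\lambda\rho_I(P,P_I)+3\zeta_I .
\end{equation}
We have $\Phi_J(a_J,s)=\Phi_{J_1}(\Phi_{J_0}(a_J,s),s)$ and $a_{J_1}=b_{J_0}$. Applying \eqref{eq:lin} first to $J_0$ and then to $J_1$, we get
\[
\left|\frac{\Phi_J(a_J,s)-b_J}{|J_0|}-(2s-s_{J_0}-s_{J_1})\right|
\le3\lambda\big(|s-s_{J_0}|+|s-s_{J_1}|\big)+6\zeta_{J_0}+3\zeta_{J_1}.
\]
The fraction on the left is nonpositive for $s=s_J$ and positive for $s=s_J+1$. These two choices bound $\Delta_J$ from below and from above.
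\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:traj}]
Work on the event of Lemma~\ref{L:run} and fix a trajectory. Let $\Gamma\ge1$ be an absolute constant, chosen below, and put $M_J=\max(\bar m_J,\Gamma^2K^{3/2})$. We prove by induction on $|I|$ that every block $I$ satisfies
\begin{equation}\label{eq:ind}
|s_I-\bar m_I|\le\Gamma K^{3/4}\sqrt{M_I}.
\end{equation}
This is trivial if $|I|=1$. Otherwise write $M=M_I$ and take $\beta=\lceil M/\sqrt K\rceil$, which is at most $H^2$ for large $K$. No constant $C$ below depends on $\Gamma$.

We use a stopping rule of Calder\'on--Zygmund type. Starting from $I$, split a block $J$ into halves whenever $|J|>1$ and $\bar m_J\le32M$. Let $\cT$ be the resulting tree of blocks and $\cT^\circ$ the set of blocks that were split. The leaves partition $I$, and $\sum_{J\in\cT^\circ}|J|\le K|I|$. Every $J\in\cT\setminus\{I\}$ has $M_J\le64M$, so the induction hypothesis gives
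\begin{equation}\label{eq:cap}
0\le s_J\le2M_J\le128M .
\end{equation}
Define
\[
\cD=\frac1{|I|}\sum_{J\in\cT^\circ}|J|\,|\Delta_J|,\qquad
\cE=\frac1{|I|}\sum_{J\in\cT^\circ}|J|\,e_J .
\]
By telescoping, $\sum_{\text{leaves}}|J|s_J-|I|s_I=\frac12\sum_{J\in\cT^\circ}|J|\Delta_J$. Leaves of length one have $s_J=\bar m_J$. The other leaves have $\bar m_J>32M$, so their total length is at most $|I|/32$. Applying \eqref{eq:ind} to them, we obtain
\begin{equation}\label{eq:close}
|s_I-\bar m_I|\le\tfrac12\cD+\tfrac1{32}\Gamma K^{3/4}\sqrt{64M}=\tfrac12\cD+\tfrac14\Gamma K^{3/4}\sqrt M .
\end{equation}
To estimate $\cD$ we bound each of $\cD$ and $\cE$ in terms of the other.

For each length $k<|I|$, group the blocks of $\cT$ of length $k$ into maximal runs, and let $R_k$ be the number of these runs. Each gap between runs contains a leaf longer than $k$. Summing over powers of two, we get
\[
\sum_kkR_k\le|I|+\sum_{\text{leaves}}|J|=2|I|.
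\]
If $J,J'\in\cT$ are adjacent blocks of length $k$, then $|s_J-s_{J'}|\le\sum_Ge_G$. Here $G$ ranges over the strict ancestors of $J$ and $J'$ up to and including their smallest common ancestor. The boundary between $J$ and $J'$ is an endpoint or the midpoint of each such $G$. So a given $G$ is used at most three times for each $k<|G|$, and
\[
\sum_kk\sum_{\substack{J,J'\in\cT\text{ adjacent}\\|J|=|J'|=k}}|s_J-s_{J'}|\le3|I|\cE .
\]
Applying Lemma~\ref{L:run} to each run now gives
\[
\sum_{J\in\cT\setminus\{I\}}|J|Z_J\le C|I|(K+\lambda^2\cE).
\]
By Lemma~\ref{L:split} it follows that
\begin{equation}\label{eq:DE}
\cD\le C(\lambda\cE+K/\lambda).
\end{equation}

In the other direction, \eqref{eq:cap} shows that for $J\in\cT^\circ\setminus\{I\}$,
\[
\frac{s_{J_0}^2+s_{J_1}^2}2-s_J^2
=\frac{d_J^2}4+\Big(\frac{s_{J_0}+s_{J_1}}2\Big)^2-s_J^2
\ge\frac{d_J^2}4-128M|\Delta_J| .
\]
Multiply by $|J|$ and sum. The left side telescopes to at most $\sum_{\text{leaves}}|J|s_J^2\le CM^2|I|$. Since also $d_I\le128M$, we get
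\[
\sum_{J\in\cT^\circ}|J|d_J^2\le C|I|(M^2+M\cD).
\]
The Cauchy--Schwarz inequality and $e_J\le d_J+|\Delta_J|$ yield
\begin{equation}\label{eq:ED}
\cE\le C\sqrt K\,(M+\cD).
\end{equation}

Our choice of $\beta$ gives $\lambda\sqrt K\le K^{3/4}/\sqrt M\le1/\Gamma$ and $K/\lambda\le2K^{3/4}\sqrt M$. So \eqref{eq:DE} and \eqref{eq:ED} imply
\[
\cD\le C_1\cD/\Gamma+C_1K^{3/4}\sqrt M
\]
for an absolute constant $C_1\ge1$. With $\Gamma=2C_1$ we get $\cD\le\Gamma K^{3/4}\sqrt M$, and \eqref{eq:close} completes the induction.

Finally take $I=(0,H]$. By \eqref{eq:ind}, $\bar m_I\le\max(4\Gamma^2K^{3/2},2s_I)$. Since $Y_I(0,0)=0$, Lemma~\ref{L:inc} shows that $\Phi_I(0,4K)>2KH$ with probability $1-o(1)$. On that event $s_I<4K$ for every trajectory, and the proposition follows.
\end{proof}

\subsection{From trajectories to random walks}

\begin{lemma}\label{L:SRW}
Let $W$ be a simple random walk started at $0$, and let $\tau$ be its exit time from $(-h,h)$, where $h\in\N^+$. With probability tending to $1$ as $h\to\infty$,
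\[
\LIS(W|_{[0,\tau)})\le Ch\log^{3/2}h .
\]
\end{lemma}

\begin{proof}
Let $H=2^K\in[2h,4h)$, and let $\tau'$ be the hitting time of $H+1$. By the strong Markov property at the hitting time of $h+1$, it suffices to bound increasing subsets of $[0,\tau')$ on which $W$ takes values in $[2,H]$.

Let $u_x(t)$ count the steps $x\to x+1$ completed by time $t$. For $x\ge1$, let $\xi_{x,i}$ count the steps $x\to x+1$ between the $(i-1)$st and the $i$th step $x\to x-1$. These variables are independent and have the law used above, and
\begin{equation}\label{eq:GW}
u_x(t)=\Psi_x(u_{x-1}(t))\qquad\text{whenever }W(t)\le x-1 .
\end{equation}
For $0\le x\le H$, after each step $x\to x+1$ the walk reaches $H+1$ before $x$ with probability at least $1/(H+1)$. Therefore
\[
\P\Big(\max_{0\le x\le H}u_x(\tau')>2KH\Big)\le(H+1)e^{-K}=o(1).
\]
Assume that this event fails and that the conclusion of Proposition~\ref{P:traj} holds.

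Let $A\subset[0,\tau')$ be increasing with values in $[1,H]$, and suppose that each time in $A$ is followed by an up-step. Let $t_x$ be the last time in $A$ with value at most $x$, or $0$ if there is none. By \eqref{eq:GW}, $q_x=u_x(t_x)$ is a trajectory with masses $m_x=u_x(t_x)-u_x(t_{x-1})$. At most $m_x+1$ times of $A$ have value $x$, so $|A|\le CHK^{3/2}$.

Now let $A$ be increasing with values in $[2,H]$, each time being followed by a down-step. Discard its last element. Replace each other time, of value $x$ say, by the next time at which a step $x-1\to x$ begins. This precedes the next element of $A$, so we obtain a set of the first kind. Every increasing set with values in $[2,H]$ is a union of sets of these two kinds.
\end{proof}

Section~\ref{s:non} needs a bound that allows small decreases. For $\kappa\ge0$, let $L_n^\kappa$ be the largest size of a set $A\subset[0,n)$ such that $S(j)\ge S(i)-\kappa$ for all $i<j$ in $A$.

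\begin{prop}\label{P:slack}
Fix $\kappa\ge0$ and let $h=\lceil3\sigma\sqrt n\rceil$. There is a constant $C_\kappa$ such that with probability at least $8/9-o(1)$,
\[
\max_{i<n}|S(i)|<h\qquad\text{and}\qquad L_n^\kappa\le C_\kappa\sqrt n\log^{3/2}n .
\]
\end{prop}

\begin{proof}
By Skorokhod embedding \cite{D} we may take $S(i)=B(T_i)$. Here $B$ is a Brownian motion with filtration $(\mathcal F_t)$, the $T_i$ are increasing stopping times with $\E T_n=\sigma^2n$, and $X_{i+1}$ is independent of $\mathcal F_{T_i}$. By Doob's inequality, $\max_{t\le T_n}|B(t)|<h$ with probability at least $8/9$.

Let $\gamma_0=0$, and let $\gamma_{k+1}$ be the first time after $\gamma_k$ at which $B$ is at distance $1$ from $B(\gamma_k)$. Then $W(k)=B(\gamma_k)$ is a simple random walk. Give the time $k$ the weight
\[
\omega_k=|\{i:\gamma_k\le T_i<\gamma_{k+1}\}|.
\]
Choose $r$ with $\P(|S(r)|\ge2)\ge1/2$. The values $S(i)$ counted by $\omega_k$ lie in an open interval of length $2$, so $\P(\omega_k>jr\mid\mathcal F_{\gamma_k})\le2^{-j}$. Hence $\E(e^{c\omega_k}\mid\mathcal F_{\gamma_k})\le2$ for some $c>0$.

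Let $\tau$ be as in Lemma~\ref{L:SRW}, and let $N\ge h$ be the bound given there, rounded up. We claim that with probability $1-o(1)$ every $W$-increasing subset of $[0,\tau)$ has total weight at most $CN$. It suffices to consider sets that are maximal under inclusion. Such a set is determined by its values $v_1\le v_2\le\cdots$, since its $j$th element must be the first visit to $v_j$ after the previous element. For a fixed sequence of at most $N$ values these visits are stopping times. So their total weight exceeds $CN$ with probability at most $2^Ne^{-cCN}$. There are at most $2^{N+2h}$ such sequences with values in $(-h,h)$, and the claim follows for large $C$.

Let $A$ be as in the definition of $L_n^\kappa$. For $i\in A$ define $k(i)$ by $\gamma_{k(i)}\le T_i<\gamma_{k(i)+1}$. On the event $\max_{t\le T_n}|B(t)|<h$ we have $k(i)<\tau$. Also $W(k(j))>W(k(i))-\kappa-2$ for $i<j$ in $A$. Split $A$ according to $W(k(i))$ modulo $\lceil\kappa\rceil+2$. Each class is mapped by $k$ onto a $W$-increasing set, whose weight is at least the size of the class. Thus $|A|\le(\lceil\kappa\rceil+2)CN$.
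\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:UB}]
We use the inequality
\begin{equation}\label{eq:sub}
\P(L_n\ge\ell N)\le\P(L_n\ge N)^\ell\qquad(\ell,N\in\N^+)
\end{equation}
from the proof of \cite[Theorem~2.1]{ABP}. It follows by restarting the walk each time an increasing subsequence of length $N$ has appeared. Proposition~\ref{P:slack} with $\kappa=0$ gives $\P(L_n\ge N)\le1/e$ for $N=\lceil C\sqrt n\log^{3/2}n\rceil$ and large $n$. Now apply \eqref{eq:sub}, and enlarge $C$ to cover small $n$.
\end{proof}

\section{Lower bound for arithmetic walks}\label{s:lower}

Here we prove the first half of Theorem~\ref{T:LB}. After rescaling, the support of $X_1$ generates $\Z$, and $S$ is irreducible and recurrent. We need two facts from Spitzer \cite[\S\S28, 29, 32]{Sp}. First, the time to hit a fixed point, or to return to $0$, exceeds $t$ with probability $O(t^{-1/2})$. Second, the potential kernel $\fa\colon\Z\to[0,\infty)$ satisfies $\fa(0)=0$ and
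\begin{equation}\label{eq:pk}
\E\,\fa(y+X_1)-\fa(y)=\one\{y=0\},\qquad
\lim_{y\to\pm\infty}\big(\fa(y+1)-\fa(y)\big)=\pm\sigma^{-2}.
\end{equation}
In particular $\fa$ is Lipschitz, and $\fa(d)+\fa(-d)\sim2d/\sigma^2$ as $d\to\infty$.

\begin{defn}
A {\bf word} $w=(m_1,\dots,m_H)\in\N^H$ stands for the increasing sequence of $|w|=\sum m_x$ letters in which $x$ appears $m_x$ times. The walk {\bf reads} $w$ by waiting for a visit to the first letter, then for a later visit to the second letter, and so on. Let $\tau(w)$ be the time at which the reading finishes, when it starts after time $0$.
\end{defn}

If $\tau(w)<n$ then $L_n\ge|w|$. Starting earlier or deleting letters never delays the finish.

\begin{prop}\label{P:LB}
There are $c,C>0$ with the following property. For every fixed $\delta>0$, with probability at least $1-C\delta-o(1)$ there is a set $E\subset\N\cap[1,\delta\sqrt n]$ with $|E|\ge c\delta\sqrt n$ such that the word $w$ consisting of $\lfloor c\log^{3/2}n\rfloor$ copies of each $x\in E$ has $\tau(w)<n$.
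\end{prop}

The first half of Theorem~\ref{T:LB} follows by taking $\delta=2\eps/c^2$. The key step is that, with probability bounded below, a slightly longer but uneven word is read faster than a constant one.

\begin{lemma}\label{L:race}
There are $\beta_0$ and $c_0,p\in(0,1/2)$ such that the following holds for all integers $\beta\ge\beta_0$ and $k\ge s\ge2\beta$. Put $g=\lfloor c_0\sqrt\beta\rfloor$, and consider the words
\[
w=(\underbrace{s,\dots,s}_{2k}),\qquad
w'=(\underbrace{s+g-\beta,\dots,s+g-\beta}_k,\ \underbrace{s+g+\beta,\dots,s+g+\beta}_k).
\]
Then $\P(\tau(w')<\tau(w))\ge p$.
\end{lemma}

\begin{proof}
Until the last paragraph we use only that $0\le g\le\beta/2$. All entries of $w'$ then lie in $[s/2,2s]$.

Read both words at once, and call a time at which either word gains a letter an event. Let $y_i$ be the position of the walk at the $i$th event, with $y_0=0$. Let $N_i,N_i'$ be the numbers of letters read by then, and let $f_i,f_i'$ be the letters awaited next. Put $d_i=|f_i-f_i'|$. Let $T$ be the first $i$ at which a word is finished or $|N_i-N_i'|>\beta k/100$. Then $T\le5sk$.

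Let $F(j)$ and $F'(j)$ be the $(j+1)$st letters of $w$ and $w'$. From the definition of the words, $|F'(j)-F'(j')|\le2|j-j'|/s+1$ and $|F'(j)-F(j)|\le C\beta k/s$. For $sk/4\le j\le sk/2$ we also have
\[
F'(j)-F(j)\ge\frac{j(\beta-g)}{s^2}-1\ge\frac{\beta k}{8s}-1.
\]
Since $f_i=F(N_i)$ and $f_i'=F'(N_i')$, it follows for $i<T$ and large $\beta_0$ that
\begin{equation}\label{eq:d}
d_i\le\frac{C\beta k}s,\qquad\text{and}\qquad
d_i\ge\frac{\beta k}{20s}\quad\text{if }\ \frac{sk}4\le N_i\le\frac{sk}2 .
\end{equation}

Put $\phi_i(y)=\fa(y-f_i)-\fa(y-f_i')$, so that $|\phi_i|\le Cd_i$. By \eqref{eq:pk} and optional stopping, the variables
\[
\eta_i=\phi_i(y_{i+1})-\phi_i(y_i)-\one\{y_i=f_i\}+\one\{y_i=f_i'\},\qquad i<T,
\]
are martingale differences. Let $U=\sum_{i<T}\eta_i$. The awaited letters change at most $4k$ times in total, each time by one. Hence $\sum_{i<T}(\phi_i(y_{i+1})-\phi_i(y_i))=O(k)$. Moreover, $y_i=f_i$ exactly when $w$ gains a letter at event $i$ and its next letter is the same. So $\sum_{i<T}\one\{y_i=f_i\}=N_T+O(k)$, and likewise for $w'$. Therefore
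\begin{equation}\label{eq:U}
|U-(N_T'-N_T)|\le Ck .
\end{equation}

Let $v_i$ be the conditional variance of $\eta_i$. If $d_i=0$ then $\eta_i=0$. Otherwise $\phi_i(y_{i+1})$ takes the two values $\phi_i(f_i)$ and $\phi_i(f_i')=\phi_i(f_i)+\fa(d_i)+\fa(-d_i)$. Its conditional mean is within $C$ of one of them, because $y_i$ is within $1$ of $f_i$ or $f_i'$. The variance of a two-valued variable is the product of the distances from its mean to its values. Thus
\[
|\eta_i|\le Cd_i,\qquad v_i\le Cd_i,\qquad\text{and}\qquad
v_i=\fa(d_i)+\fa(-d_i)-1\ \text{ if }y_i=f_i\ne f_i'.
\]
By \eqref{eq:d} we have $\sum_{i<T}v_i\le C\beta k^2$, and so $\E U^2\le C\beta k^2$. The Burkholder--Rosenthal inequality \cite[Theorem~2.11]{HH} gives
\[
\E U^4\le C\,\E\Big(\sum_{i<T}v_i\Big)^2+C\,\E\max_{i<T}\eta_i^4\le C\beta^2k^4 .
\]

Let $G$ be the event that $|N_T-N_T'|\le\beta k/100$. By \eqref{eq:U} and Chebyshev's inequality, $\P(G)\ge1-C/\beta$. On $G$ one of the words is finished, so $N_T>sk$. Then at least $sk/10$ indices $i<T$ have $y_i=f_i$ and $sk/4\le N_i\le sk/2$. Each of them has $v_i\ge c\beta k/s$ by \eqref{eq:d}. Consequently $\E U^2\ge c\beta k^2$. As $\E U=0$, H\"older's inequality yields
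\[
2\,\E\max(U,0)=\E|U|\ge\frac{(\E U^2)^{3/2}}{(\E U^4)^{1/2}}\ge c\sqrt\beta\,k .
\]
By the Paley--Zygmund inequality, $\P(U\ge c_1\sqrt\beta\,k)\ge c_2$ for some $c_1,c_2\in(0,1)$.

Choose $c_0=c_1/4$ and $\beta_0$ large. With probability at least $c_2/2$, both $G$ and $U\ge c_1\sqrt\beta\,k$ hold. In that case \eqref{eq:U} gives $N_T'-N_T>2gk=|w'|-|w|$. Hence $N_T<|w|$, and the finished word is $w'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:LB}]
Fix a small $\theta>0$. For an integer $s$ put
\[
\beta=\lfloor\theta s^{2/3}\rfloor,\qquad g=\lfloor c_0\sqrt\beta\rfloor,\qquad s^\pm=s+g\pm\beta .
\]
Choose $s_0$ so that for $s\ge s_0$ we have $\beta_0\le\beta\le s/2$ and $\frac12c_0\sqrt\theta\,s^{1/3}\le g\le s^{1/3}$. If $\theta$ is small enough, there is $c_3>0$ such that for $s\ge s_0$,
\begin{equation}\label{eq:pot}
\frac{(s^-)^{2/3}+(s^+)^{2/3}}2\ge s^{2/3}+c_3,\qquad
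\frac1{s^-}+\frac1{s^+}\le\frac2s,\qquad
\frac{s^-+s^+}2\le s+s^{1/3}.
\end{equation}
Indeed, by Taylor's formula the gain in the first inequality is at least
\[
\tfrac23gs^{-1/3}-C\beta^2s^{-4/3}\ge\tfrac13c_0\sqrt\theta-C\theta^2 .
\]
The second inequality is equivalent to $\beta^2\le g(s+g)$, and the third says that $g\le s^{1/3}$.

Fix an even integer $b\ge64/p$. Let $J$ be maximal with $H=b^{4J}\le\delta\sqrt n$. For large $n$ we have $J\ge c\log n$, with $c$ independent of $\delta$. For $0\le j<J$, divide $(0,H]$ into $h_j=b^{J+j+1}/2$ intervals of length $2k_j$, where $k_j=b^{3J-j-1}$. We call these the $j$-intervals.

We define deterministic families $\cW_j$ of words, such that for $j<J$ each word in $\cW_j$ is constant on every $j$-interval. The family $\cW_0$ consists of the single word $w_0=(2s_0,\dots,2s_0)$. For $w\in\cW_j$, call a $j$-interval active if the value $s$ of $w$ on it is at least $s_0$. To modify an active interval is to replace $s$ by $s^-$ on its lower half and by $s^+$ on its upper half. Let $\cW_{j+1}$ consist of all words obtained from some $w\in\cW_j$ by modifying any set of active intervals. Then
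\[
|\cW_j|\le2^{h_0+\dots+h_{j-1}}\le2^{2h_j/b}\le e^{ph_j/32}.
\]
For large $J$, the entries of words in $\cW_j$ are positive and at most $2^{j+1}s_0\le k_j$. By the second inequality in \eqref{eq:pot}, every word in $\cW_j$ satisfies $\sum_x1/m_x\le H/(2s_0)$. So at least half of its $j$-intervals are active.

Fix $w\in\cW_j$ and an active interval $(y,y+2k_j]$. At the time when $w$ has been read through level $y$, the walk is at $y$. Call the interval successful if its modified version, read from that time on, is finished before $w$ has been read through level $y+2k_j$. By the strong Markov property these events are independent for different intervals. By Lemma~\ref{L:race} each has probability at least $p$. Chernoff's bound shows that at least $ph_j/4$ intervals are successful, except with probability $e^{-ph_j/16}$. Since $\sum_j|\cW_j|e^{-ph_j/16}=o(1)$, with probability $1-o(1)$ this holds for all $j<J$ and all $w\in\cW_j$ simultaneously.

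On this event, obtain $w_{j+1}$ from $w_j$ by modifying all successful intervals. Starting earlier never delays a reading, so induction over the intervals gives $\tau(w_{j+1})\le\tau(w_j)$. Write $\langle\cdot\rangle_j$ for the average over the entries $m$ of $w_j$. By \eqref{eq:pot} and Jensen's inequality,
\[
\langle m^{2/3}\rangle_{j+1}\ge\langle m^{2/3}\rangle_j+c_3p/4,\qquad
\langle m\rangle_{j+1}\le\langle m\rangle_j+\langle m\rangle_j^{1/3}.
\]
Thus $\langle m^{2/3}\rangle_J\ge cJ$ and $\langle m\rangle_J\le CJ^{3/2}$. Let $E$ be the set of levels at which $w_J$ has $m_x^{2/3}\ge cJ/2$. By H\"older's inequality,
\[
cJ/2\le\langle m\rangle_J^{2/3}\,(|E|/H)^{1/3},
\]
so $|E|\ge c'H$. The required word is obtained from $w_J$ by deleting letters, and is therefore finished by time $\tau(w_0)$.

Finally, $\tau(w_0)$ is a sum of $2s_0H$ waiting times. Each is distributed either as the return time to $0$ or as the hitting time of $1$. Truncating them at $n$ and using Markov's inequality, we get $\P(\tau(w_0)\ge n)\le CH/\sqrt n\le C\delta$.
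\end{proof}

\section{Non-arithmetic walks}\label{s:non}

It remains to prove Theorem~\ref{T:AC} and the second half of Theorem~\ref{T:LB}. In this section $S$ is not arithmetic. By the Chung--Fuchs theorem \cite{CF} it visits every open interval infinitely often.

Fix $\kappa\ge1$. For $r\in\N^+$, let $\nu_r$ be the number of times $t\ge1$ with $|S(t)|\le\kappa$ that precede the first $t\ge1$ with $|S(t)|<1/r$. When $\nu_r$ is typically large, an increasing set can be enlarged to a much bigger nearly increasing one. This gives the following bound.

\begin{lemma}\label{L:fine}
There is a constant $C$, and for each $\delta>0$ a constant $D$, with the following property. Suppose that the positive integers $r=r(n)$ and $k=k(n)$ satisfy $\mu:=\E\min(\nu_r,k)\ge\delta k$. Put
\[
N=\big\lceil Dr\sqrt n+C\mu^{-1}\sqrt n\log^{3/2}n\big\rceil .
\]
Then $\P(L_n\ge N)\le1/e$ for all large $n$.
\end{lemma}

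\begin{proof}
Let $h=\lceil3\sigma\sqrt n\rceil$, and cover $[-h,h)$ by the $2rh$ bins $[i/r,(i+1)/r)$. If $D$ is large, then $N\ge4rh$, and the number of weakly increasing sequences of $N$ bins is at most $\binom{N+2rh}{2rh}\le e^{\delta N/32}$.

Fix such a sequence, and let $t_1<\dots<t_N$ be the earliest times at which $S$ visits its bins in order. For at least $N-2rh\ge N/2$ indices $j$, the $j$th and $(j+1)$st bins coincide. For these $j$, the walk comes back within distance less than $1/r$ of $S(t_j)$ no later than $t_{j+1}$. The visits to $[S(t_j)-\kappa,S(t_j)+\kappa]$ after $t_j$ and before this return are counted by independent copies of $\nu_r$. By Chernoff's bound there are at least $\mu N/4$ such visits in total, except with probability $e^{-\delta N/16}$. Along all these visits the walk never decreases by more than $2\kappa+1$.

Take a union bound over the sequences. Outside an event of probability $e^{-\delta N/32}$, the conditions $L_n\ge N$ and $\max_{i<n}|S(i)|<h$ imply $L_n^{2\kappa+1}\ge\mu N/4$. With $C=5C_{2\kappa+1}$, Proposition~\ref{P:slack} gives $\P(L_n\ge N)\le1/9+o(1)$.
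\end{proof}

\begin{proof}[Proof of the second half of Theorem~\ref{T:LB}]
Take $\kappa=1$. As $r\to\infty$, $\nu_r$ increases to the number $\nu_\infty$ of visits to $[-1,1]$ before the first return to $0$. We claim that $\E\nu_\infty=\infty$.

If the return is not certain, then $\nu_\infty=\infty$ with positive probability. If it is certain, then $-X_1$ almost surely lies in the countable set of atoms of the variables $S(t)$. So $S$ is an irreducible recurrent chain on a countable subgroup of $\R$, which is dense because $S$ is not arithmetic. Counting measure is invariant, so each nonzero state is visited once on average in an excursion from $0$. This proves the claim.

Given $R$, we can therefore fix $r$ and $k$ with $\mu\ge R$. Lemma~\ref{L:fine} and \eqref{eq:sub} give $\E L_n\le2N$ for large $n$. Hence $\limsup_n\E L_n/(\sqrt n\log^{3/2}n)\le2C/R$, and $R$ is arbitrary.
\end{proof}

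\begin{proof}[Proof of Theorem~\ref{T:AC}]
The law of $X_1$ is a mixture that gives some weight $p_1>0$ to a law supported on an interval $[-u,u]$ with density at most $\Lambda<\infty$.

For the upper bound take $\kappa=2u+1$, and condition on the first step being drawn from this component. Consider the first $k$ times $t\ge1$ with $|S(t)-X_1|\le u+1$. These times and the values $S(t)-X_1$ are independent of $X_1$. At each of them $|S(t)|\le\kappa$, and $|S(t)|<1/r$ has probability at most $2\Lambda/r$. In between, $|S(t)|>1$. Hence
\[
\P(\nu_r\ge k)\ge p_1(1-2\Lambda k/r)\ge p_1/2\qquad\text{for }k=\lfloor r/(4\Lambda)\rfloor .
\]
Lemma~\ref{L:fine} with $\delta=p_1/2$ and $r=\lceil\log^{3/4}n\rceil$ gives $\P(L_n\ge C\sqrt n\log^{3/4}n)\le1/e$. The upper bound now follows from \eqref{eq:sub}.

For the lower bound we find an arithmetic walk inside $S$. The convolution of a bounded density with itself is continuous. So after passing to even times and rescaling, we may assume that the law of $X_1$ dominates $p_2$ times Lebesgue measure on an interval $[\alpha,\alpha+2]$, where $p_2>0$. Generate a step from $y$ by tossing a coin with success probability $p_2$. On success, move to $\lceil y+\alpha\rceil$ plus an independent uniform variable on $[0,1)$. Otherwise use the remaining part of the law of $y+X_1$.

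Let $\theta_0<\theta_1<\cdots$ be the times of the successes, and write $S(\theta_i)=V_i+U_i$ with $V_i\in\Z$ and $U_i\in[0,1)$. The mark $U_i$ is uniform and independent of $V_0,\dots,V_i,U_0,\dots,U_{i-1}$. The construction commutes with integer translations, so the pairs $(U_i,V_{i+1}-V_i)$ are i.i.d. By Wald's identities, $S(\theta_i)-S(\theta_0)$ has mean zero and variance $i\sigma^2/p_2$. It differs from $V_i-V_0$ by less than $1$. Thus $V_i-V_0$ is an arithmetic walk with mean zero and finite positive variance.

Rescale this walk so that its steps generate $\Z$, and apply Proposition~\ref{P:LB} with $n'=\lfloor p_2n/2\rfloor$ in place of $n$. Note that $\theta_{n'}<n$ with probability $1-o(1)$. Let $M=\lfloor c\log^{3/2}n'\rfloor$.

Fix a set $E\subset\N\cap[1,\delta\sqrt{n'}]$ with $|E|\ge c\delta\sqrt{n'}$, and read the word with $M$ copies of each $x\in E$. The marks at the reading times are i.i.d.\ uniform. Call $x\in E$ poor if its $M$ marks contain no increasing subsequence of length at least $\sqrt M$. Different levels are poor independently, each with a probability $\pi_M$ that tends to $0$ by \cite{LS,VK}. So more than half of $E$ is poor with probability at most $2^{|E|}\pi_M^{|E|/2}$. Summed over all of the at most $2^{\delta\sqrt{n'}}$ sets $E$, this is $o(1)$.

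In particular, we may assume that at most half of the set $E$ given by Proposition~\ref{P:LB} is poor. Concatenating the increasing subsequences found at its other levels gives
\[
L_n\ge\tfrac12|E|\sqrt M\ge c\delta\sqrt n\log^{3/4}n
\]
with probability at least $1-C\delta-o(1)$. Take $\delta=\eps/c$.
\end{proof}

\section{Open Questions}\label{s:open}

Our theorems determine $L_n$ only up to constant factors. For a related problem in white noise, the leading asymptotics are obtained in \cite{COP}.

\begin{question}
Let $S$ be the simple random walk. Does $L_n/(\sqrt n\log^{3/2}n)$ converge in distribution to a constant multiple of $\max_{0\le s\le t\le1}(B(t)-B(s))$, where $B$ is a Brownian motion?
\end{question}

When the step law is singular but not arithmetic, Theorem~\ref{T:LB} gives an upper bound but does not identify the order.

\begin{question}
What is the order of $\E L_n$ when the steps are uniform on $\{\pm1,\pm\sqrt2\}$?
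\end{question}

\end{document}
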